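\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\TT}{\mathbb T}\newcommand{\ms}{\mathbf M}
\newcommand{\Gr}{\mathcal G}\newcommand{\CC}{\mathcal C}\newcommand{\KK}{\mathcal K}
\newcommand{\e}{\epsilon}\newcommand{\Si}{\Sigma}\newcommand{\om}{\omega}
\newcommand{\pd}{\partial}\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Asymptotic integrality of minimizers mod $v$]{Asymptotic integrality of minimizers mod $v$: rough metrics and elliptic integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}
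\begin{document}
\begin{abstract}
Liu proved that, in a smooth Riemannian metric, the area-minimizers mod $v$ in a fixed integral homology class are integral currents once $v$ is large. We extend this theorem to Dini continuous metrics and, in dimension or codimension one, to all continuous integrands. The proofs use no regularity theory. In every other dimension and codimension, the theorem holds for metrics with modulus of continuity $|\log r|^{-p}$ exactly when $p>1$.

In dimension at least $2$ and codimension at least $4$, the theorem fails for smooth elliptic integrands. The reason is a surface in $\R^6$ that minimizes a smooth elliptic integrand with constant coefficients and has an interior point of infinite density.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The surfaces in this paper are $d$-dimensional integral currents or currents mod $v$, with $v\ge2$, in a closed connected smooth manifold $M^{d+c}$. An integrand $F$ continuously assigns a positive weight to each unoriented tangent $d$-plane of $M$. A cycle $T$ is $F$-minimizing if its weighted area $F(T)$ is least in its homology class.

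Area-minimizing integral currents have singular sets of codimension at least $2$ \cite{A}, whereas the sharp bound mod $v$ is codimension $1$ \cite{DHMS}. Morgan \cite{M1} found boundaries for which minimizing hypersurfaces mod $v$ are nevertheless integral. Liu \cite{L1} then proved that the area of every smooth metric is \emph{asymptotically integral}: for each $[\Si]\in H_d(M,\Z)$ and all large $v$, every minimizer in $[\Si\bmod v]$ is an integral current. In \cite{L2} he identified the homology class of this current and interpreted the result as a Hasse principle. The abstract of an earlier arXiv version of \cite{L2} conjectured that the principle extends to other variational problems, including minimizers of elliptic functionals.

Liu's proof combines the monotonicity formula with the regularity theory of \cite{DHMS}, so it needs a Riemannian metric with several derivatives. We show how far this hypothesis can be relaxed.

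\begin{thm}\label{sum}
\begin{enumerate}
\item If $d=1$ or $c=1$, every integrand is asymptotically integral.
\item Let $d,c\ge2$ and $p>0$. Area is asymptotically integral for all metrics with modulus of continuity $O(|\log r|^{-p})$, on all $M^{d+c}$, if and only if $p>1$.
\item If $d\ge2$ and $c\ge4$, some smooth elliptic integrand on the torus $\TT^{d+c}$ is not asymptotically integral.
\end{enumerate}
\end{thm}

The positive statements come from the following quantitative result. We fix a smooth background metric $g_M$, and we measure moduli of continuity in a fixed finite atlas.

\begin{thm}\label{main}
Assume
\begin{itemize}
\item $d,c\ge1$, and $F$ is an integrand on $M$ with $\Lambda^{-1}\le F\le\Lambda$,
\item either $d=1$, or $c=1$, or $F$ is the area integrand of a metric $g$ with $\Lambda^{-1}g_M\le g\le\Lambda g_M$ whose modulus of continuity $\mu$ satisfies $\int_0^1\mu(r)\,dr/r<\infty$.
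\end{itemize}
Then there is a constant $C$, depending only on $M$, $\Lambda$ and, in the last case, $\mu$, such that
\begin{itemize}
\item every $F$-minimizing mod $v$ cycle $T$ with $v\ge CF(T)$ is integral,
\item if $[\Si]\in H_d(M,\Z)$ and $v\ge C\inf_{Z\in[\Si]}F(Z)$, then every minimizer in $[\Si\bmod v]$ is represented by an $F$-minimizing integral cycle in a class $[\Si]+v[\Pi]$ with $[\Pi]$ torsion.
\end{itemize}
\end{thm}
\begin{rem}
A compact set of smooth metrics has a neighborhood on which $\Lambda$ and $\mu$ are uniform, so this contains \cite[Theorem 1.2]{L1}. For smooth metrics, the linear threshold is implicit in the proof of \cite[Theorem 1.3]{L1}, and the statement on $[\Pi]$ is in \cite{L2}.
\end{rem}
\begin{rem}
If $c=1$ and $F$ is smooth and elliptic, these minimizers mod $v$ inherit the regularity of integral minimizers proved in \cite{SSA}.
\end{rem}

The negative statements come from a Lavrentiev gap that persists for every $v$:
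\begin{equation}\label{gap}
\inf_{Z\in[\Si\bmod v]}F(Z)<\inf_{Z\in[\Si]}F(Z)\qquad\text{for all }v\ge2.
\end{equation}
In the gap examples of \cite{L1,L2}, by contrast, the metric depends on $v$.

\begin{thm}\label{rough}
Suppose
\begin{itemize}
\item $d,c\ge2$,
\item $\Si\subset M$ is a closed connected oriented embedded $d$-dimensional submanifold whose class $[\Si]$ is not torsion.
\end{itemize}
Then $M$ has a Riemannian metric with modulus of continuity $O(1/|\log r|)$ such that
\begin{itemize}
\item its area integrand satisfies \eqref{gap},
\item minimizers in $[\Si\bmod v]$ exist, and for large $v$ none of them is integral.
\end{itemize}
\end{thm}

\begin{thm}\label{ell}
If in addition $c\ge4$, both conclusions of Theorem \ref{rough} hold for some smooth elliptic integrand on $M$.
\end{thm}

Thus the conjectured extension to elliptic functionals is false. Our notion of ellipticity (Definition \ref{defell}) implies Almgren's condition over $\Z$ and over every $\Z/v\Z$, with a constant independent of $v$. The local model is the following.

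\begin{thm}\label{dens}
There are a smooth elliptic integrand $F$ with constant coefficients on $\R^6$, and a $2$-dimensional integral current $T$ bounded by a smooth embedded circle that avoids $0$, such that
\begin{itemize}
\item $T$ minimizes $F$ among integral currents with the same boundary,
\item $\lim_{r\to0}r^{-2}\|T\|(B_r(0))=\infty$,
\item for each $v\ge2$, some current mod $v$ with boundary $\pd T\bmod v$ has energy less than $F(T)$.
\end{itemize}
\end{thm}
\begin{rem}
No monotonicity formula is available for general elliptic integrands; see \cite{DR}. Theorem \ref{dens} shows that even upper density bounds fail for their minimizers. We know of no earlier example of this.
\end{rem}
\begin{rem}
For $d,c\ge2$ we leave two cases open: smooth elliptic integrands with $c\in\{2,3\}$, and metrics whose modulus is $o(1/|\log r|)$ but not Dini.
\end{rem}

\subsection{Sketch of proof}
If the density ratios of a mod $v$ cycle are much smaller than $v$, so are the coefficients of its cubical approximations. These approximations are then integral cycles, and so is their limit. This observation replaces \cite{DHMS}. For hypersurfaces we use De Giorgi's iteration for a circle-valued function instead.

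For Theorem \ref{rough}, an almost holomorphic annulus swept out by $(k,k+1)$ torus knots joins a plane of multiplicity $k$ to a plane of multiplicity $k+1$ at a smaller scale. A conformal change of size $k^{-2}$ makes it calibrated.

For Theorem \ref{dens} we use $f(w)=e^{kw}m(w)$, where $m:\C\to\C^3$ is doubly periodic and has a zero. This self-similar surface passes through the origin once at every scale. For suitable $m$ and large $k$, we build an elliptic integrand for which the K\"ahler form calibrates $f$.

Building an integrand around a prescribed solution is a standard way to find singular minimizers, as in \cite{SY}. The closest precedent is the work of Guerra and Tione \cite{GT}, who construct a strongly polyconvex integrand with a well on the gradients of a spiralling map in two dimensions. Their minimizer is Lipschitz, so its graph has bounded density. Metrics adapted to a prescribed almost holomorphic surface appear in \cite{DDH}. We move our examples into $M$ by gluing calibrations, following \cite{HL,Z}.

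\section{Preliminaries and Lemmas}
Constants denoted by $C$ may change from line to line and never depend on $v$.

\subsection{Mod $v$ currents and integrands}
We refer to \cite[4.2.26]{Fe} and \cite{Fl}. A mod $v$ current $T$ of finite mass has a \emph{representative}: a rectifiable current congruent to $T$ with multiplicity at most $v/2$. The measure $\|T\|$, the mass $\ms(T)$ and the planes $\pm\vec T$ are those of a representative. A mod $v$ cycle is \emph{integral} if it has a representative with zero boundary.

We regard an integrand as an even function on unit simple $d$-vectors, extended homogeneously, and set $F(T)=\int F(x,\vec T)\,d\|T\|$. Let $\phi$ be a smooth closed form plus the differential of a $C^1$ form. It \emph{calibrates} an integral current $T$ if $\phi\le F$ on simple vectors, with equality on $\vec T$ almost everywhere. In that case $F(T)=T(\phi)=Z(\phi)\le F(Z)$ whenever $Z-T$ is a cycle that vanishes in real homology.

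\subsection{Elliptic integrands}\label{secell}
Let $\Gr$ be the manifold of unit simple $d$-vectors in $\R^n$. A \emph{projection sum} is a function $\sum_j|\alpha_j|$ on $\Gr$, where the $\alpha_j$ are finitely many simple covectors. Such sums underlie Morgan's calibrations mod $v$ \cite{M2}. Let $\CC$ be the set of continuous functions that are suprema of projection sums. It contains $1=\sup_\xi|\langle\xi,\cdot\rangle|$. It is closed under sums, positive multiples, maxima and rotations, and under uniform limits when the limit is positive.

\begin{defn}\label{defell}
An integrand is \emph{elliptic} if there is $\e>0$ with $F(x,\cdot)-\e\in\CC$ for all $x$.
\end{defn}

\begin{lem}\label{jet}
\begin{enumerate}
\item Each $1$-jet at $\xi\in\Gr$ with positive value is the jet of a unique simple covector, which depends smoothly on $\xi$ and on the jet.
\item If $h$ is smooth, even and small in $C^2(\Gr)$, then $1+h\in\CC$.
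\end{enumerate}
\end{lem}
\begin{proof}
The simple covectors positive on $e_1\wedge\dots\wedge e_d$ are $a\bigwedge_i(e^i+\sum_jb_{ij}e^{d+j})$ with $a>0$. Their jets are $(a,ab_{ij})$, which gives (1). For (2), let $\alpha$ have the jet of $1+h$ at $\xi$. The function $1-|\langle\xi,\cdot\rangle|$ has nondegenerate minima at $\pm\xi$ and is positive elsewhere. The function $1+h-|\alpha|$ is uniformly close to it, is $C^2$-close near $\pm\xi$, and has zero jet at $\pm\xi$. Hence $|\alpha|\le1+h$, with equality at $\xi$.
\end{proof}

By (2), the area of every continuous metric is elliptic. A simple covector $\alpha$ is the pullback of the volume form under a linear map $p:\R^n\to\R^d$. Pushing forward by $p$ shows that a flat disc $D$ minimizes $\int|\alpha|$ for its boundary, over $\Z$ and over $\Z/v\Z$. So an elliptic $F$ with constant coefficients satisfies Almgren's condition $F(R)-F(D)\ge\e(\ms(R)-\ms(D))$ whenever $\pd R=\pd D$.

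Moreover, for open $U$, the quantity $\int_U|\alpha(\vec T)|\,d\|T\|$ is the integral of the masses in $U$ of the slices of $T$ by $p$. By Fatou's lemma it is lower semicontinuous under flat convergence. A Vitali covering by balls on which $\vec T$ is nearly constant in measure gives the same for every elliptic $F$. By the compactness theorem, elliptic integrands therefore have minimizers in every mod $v$ homology class.

\subsection{A priori density bounds}
\begin{lem}\label{bound}
In the setting of Theorem \ref{main}, suppose that $F$ is the area of a Dini metric or that $d=1$. There are $r_0,C>0$ such that every $F$-minimizing mod $v$ cycle $T$ with $v>\ms(T)/r_0$ satisfies
\[\|T\|(B_r(x))\le C\,\ms(T)\,r^d\qquad(x\in M,\ r\le r_0).\]
\end{lem}
\begin{proof}
For a Dini metric this is the usual cone comparison. Take coordinates centered at $x$ in which $g(x)$ is Euclidean, and let $m(r)$ be the Euclidean mass of $T$ in the coordinate ball of radius $r$. Replacing $T$ in this ball by the cone over its slice gives $m(r)\le(1+C\mu(Cr))\frac rd m'(r)$ for almost every small $r$. Thus $(\log m)'\ge d/r-C\mu(Cr)/r$ where $m>0$. Since $m$ is increasing, integration gives the bound.

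Let $d=1$, with $2r_0$ below the injectivity radius. Choose a closed ball $B$ about $x$, of radius between $r_0$ and $2r_0$, such that $\pd(T\res B)$ has mass at most $\ms(T)/r_0<v$. The coefficients of its representative sum to a multiple of $v$, hence to $0$. So it equals $\sum_{i=1}^l(q_i-p_i)$ with $2l\le\ms(T)/r_0$. Let $D$ be the distance on $B$ given by $F$-length, and label the points so that $\sum D(p_i,q_i)$ is least. Kantorovich duality gives a function $u$, $1$-Lipschitz for $D$, with $u(q_i)-u(p_i)=D(p_i,q_i)$. Put
\[n(s)=\#\{i:u(p_i)<s<u(q_i)\}\le l<v/2.\]
The slice of $T\res B$ at $u=s$ has total coefficient $\pm n(s)$ mod $v$, so its mass is at least $n(s)$. By the coarea formula, $F(T\res u^{-1}(J))\ge\int_Jn$ for every Borel set $J$. Minimality gives $F(T\res B)\le\sum D(p_i,q_i)=\int_\R n$, so equality holds for every $J$. Taking $J=u(B_r(x))$ gives $F(T\res B_r(x))\le2\Lambda rl$.
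\end{proof}

\subsection{Lifting to integral cycles}
\begin{lem}\label{lift}
There is $\e_0=\e_0(N)>0$ with the following property. Let $T$ be a compactly supported mod $v$ cycle of finite mass in $\R^N$. If, for some $r_0>0$, we have $\|T\|(B_r(x))\le\e_0vr^d$ for all $x$ and all $r\le r_0$, then $T$ is integral.
\end{lem}
\begin{proof}
Choose polyhedral mod $v$ cycles $P_i\to T$, supported in a fixed ball, with $\ms(P_i)\to\ms(T)$ \cite{Fl}. Then $\|P_i\|\to\|T\|$ weakly. Apply the Federer--Fleming projection \cite{FF} to $P_i$ on the cubical grid of side $\delta$, choosing the center separately in each cell. In a cell of dimension greater than $d$, radial projection from a suitable center multiplies the mass lying in that cell by at most $C(N)$. We obtain a mod $v$ cycle $\sum a_\sigma\sigma$ on the $d$-faces, at flat distance at most $C\delta\ms(P_i)$ from $P_i$, with
\[|a_\sigma|\delta^d\le C\|P_i\|(B_{C\delta}(\sigma)).\]
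Here the $a_\sigma$ are integers in $(-v/2,v/2]$.

For fixed $\delta$ only finitely many such chains can occur, so one of them, $Z_\delta$, occurs for infinitely many $i$. It satisfies the same estimates with $T$ in place of $P_i$. For small $\delta$ this gives $|a_\sigma|\le C\e_0v$. Regard $Z_\delta$ as an integral chain. The coefficients of $\pd Z_\delta$ are multiples of $v$ of size at most $2NC\e_0v$. So they vanish if $\e_0$ is small.

As $\delta\to0$, a subsequence of $Z_\delta$ converges in the flat norm to an integral cycle $Z$, congruent to $T$, with $\|Z\|\le C\|T\|$. Both $Z$ and any representative $S$ of $T$ have multiplicity at most $C\e_0v<v/2$ almost everywhere. Their multiplicities are congruent mod $v$, so $Z=S$.
\end{proof}

\begin{lem}\label{hyp}
Let $c=1$ and $\Lambda^{-1}\le F\le\Lambda$. If $T$ is an $F$-minimizing mod $v$ cycle and $v\ge C(M,\Lambda)\ms(T)$, then $T$ is integral.
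\end{lem}
\begin{proof}
Put $n=d+1$. Choose finitely many coordinate balls $B_2\subset\R^n$ whose subballs $B_{1/2}$ cover $M$. In one of them, $T$ is the boundary of an $n$-chain, that is, of a function $h:B_2\to\Z/v\Z$ whose level sets have finite perimeter. Its energy there is $\int|h^+-h^-|\,F\,d\mathcal H^d$ over the jump set, where $|a|$ denotes the distance to $0$ in $\R/v\Z$.

The function $h$ also minimizes among finitely valued competitors $h'$ with values in $\R/v\Z$. Indeed, the energy of $\lfloor h'+s\rfloor$, averaged over $s\in[0,1)$, is at most that of $h'$. By Poincar\'e's inequality for $ve^{2\pi ih/v}$, we may subtract a value of $h$ so that $\psi=|h|$ satisfies $\int_{B_1}\psi\le C\ms(T)$.

For $0\le j\le v/6$, let $\Phi:\R/v\Z\to[-j,j]$ be the continuous map that is the identity on $[-j,j]$ and affine on the complementary arc. Its slope on that arc has size at most $1/2$. Therefore
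\begin{gather*}
|\Phi(a)-\Phi(b)|\le|a-b|-\tfrac12\big|(|a|-j)_+-(|b|-j)_+\big|,\\
|\Phi(a)-a|\le2(|a|-j)_+.
\end{gather*}
Replacing $h$ by $\Phi\circ h$ in $B_\rho$ gives $|D(\psi-j)_+|(B_\rho)\le C\int_{\pd B_\rho}(\psi-j)_+$ for almost every $\rho<1$. By Sobolev's inequality,
\[\|(\psi-j)_+\|_{L^{n/(n-1)}(B_\rho)}\le C\int_{\pd B_\rho}(\psi-j)_+.\]
Set $j_i=(1-2^{-i})v/6$, $r_i=(1+2^{-i})/2$ and $Y_i=v^{-1}\int_{B_{r_i}}(\psi-j_i)_+$. Averaging over $\rho\in(r_{i+1},r_i)$ and using the inequalities of H\"older and Chebyshev gives $Y_{i+1}\le C4^iY_i^{1+1/n}$. Since $Y_0\le C\ms(T)/v$ is small, $Y_i\to0$.

Thus $h$ lifts on $B_{1/2}$ to an integer-valued function bounded by $v/6$. The boundary of this lift has multiplicity at most $v/3$, so it agrees in $B_{1/2}$ with any representative of $T$. That representative therefore has no boundary.
\end{proof}

\subsection{Integrands with prescribed calibrated planes}
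\begin{lem}\label{ext}
Let $\phi$ be a $d$-covector on $\R^n$, and let $K\subset\Gr\cap\{\phi>0\}$ be compact. Assume the following.
\begin{itemize}
\item[(i)] For each $\eta\in\Gr\setminus\pm K$ there is $Q\in\CC$ with $Q\le\phi$ on $K$ and $Q(\eta)>|\phi(\eta)|$.
\item[(ii)] There are $A>0$, finitely many open sets $W_i$ covering $K$, and submanifolds $\KK_i\supset K\cap W_i$ of $\Gr$, such that each $\xi\in K\cap W_i$ has a projection sum $P_\xi$ with these properties. No term of $P_\xi$ vanishes at $\xi$, and $P_\xi<\phi$ on $K\setminus\{\xi\}$. For $\eta$ near $\xi$,
\[|(\phi-P_\xi)(\eta)|\le A|\eta-\xi|^2,\qquad(\phi-P_\xi)(\eta)\ge A^{-1}|\eta-\xi|^2\ \text{ if }\eta\in\KK_i.\]
\end{itemize}
Then there is a smooth elliptic $F\ge|\phi|$ on $\Gr$, with equality exactly on $\pm K$.

The same conclusion holds for $\phi\wedge dy$ and $K\wedge e$ in $\R^n\times\R^l\times\R^{l'}$, where $dy$ and $e$ are the unit $l$-covector and $l$-vector of $\R^l$.
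\end{lem}
\begin{proof}
\emph{Step 1: the integrand near $K$.} Let $\rho=\rho_0+\sum\chi_i\dist^2(\cdot,\KK_i)$. Here $\rho_0\ge0$ is smooth and vanishes exactly on $K$. The cutoff $\chi_i\ge0$ is supported in the part of $W_i$ where the squared distance is smooth, and at each point of $K$ some $\chi_i$ equals $1$. At such a point $\xi$, the Hessian of $\rho$ dominates that of $\dist^2(\cdot,\KK_i)$. The Hessian of $\phi-P_\xi$ is uniformly bounded, and uniformly positive on $T_\xi\KK_i$. So for a large constant $L$, the function $u=\phi+L\rho$ has the following property for every $\xi\in K$: the difference $u-P_\xi$ has a nondegenerate minimum $0$ at $\xi$ and is positive on $K\setminus\{\xi\}$.

\emph{Step 2: supporting functions.} Fix $\xi\in K$. For $\eta$ near $\xi$ and small $\e>0$, use Lemma \ref{jet}(1) to perturb one term of $P_\xi$ so that the new sum $P'_\eta$ has the $1$-jet of $u-\e$ at $\eta$. Then $u-\e-P'_\eta$ is convex, hence nonnegative, on a fixed coordinate ball about $\xi$. It is positive on a fixed neighborhood of the part of $K$ outside that ball. By compactness, $K$ has an open neighborhood $V\subset\{\phi>0\}$ such that, for all small $\e$, each $\eta\in V$ has a projection sum $P'_\eta\le u-\e$ on $V$ with equality at $\eta$. These sums are uniformly Lipschitz. Thus $Q_1=\sup_{\eta\in V}P'_\eta$ belongs to $\CC$ and equals $u-\e$ on $V$.

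\emph{Step 3: extension.} Multiply each function in (i) by a factor slightly below $1$. By compactness, a maximum of finitely many of them gives $Q_2\in\CC$ with $Q_2<\phi$ on $K$ and $Q_2>|\phi|$ outside $\pm V$. Fix $\e$ so small that $Q_2+\e<\phi$ on $K$. Then $F_0=\e+\max(Q_1,Q_2)$ equals $u$ near $K$, and $F_0>|\phi|$ outside $\pm K$.

\emph{Step 4: smoothing.} Let $F_\delta$ be the average of $F_0$ over rotations, against a smooth approximate identity on $SO(n)$. Then $F_\delta$ is smooth and $F_\delta-\e/2\in\CC$. Let $\chi$ be an even cutoff, equal to $1$ near $\pm K$ and supported where $F_0$ is smooth. Set $F=F_\delta+\chi(F_0-F_\delta)$. The last term tends to $0$ in $C^2$, so Lemma \ref{jet}(2) gives $F-\e/4\in\CC$ for small $\delta$. Also $F=F_0$ near $\pm K$, and $F\to F_0$ uniformly. Hence $F>|\phi|$ outside $\pm K$ for small $\delta$.

\emph{Step 5: products.} For a simple $(d+l)$-vector $\eta$, let $\eta'\wedge e$ be its orthogonal projection to $\Lambda_d\R^n\wedge e$. Then $\eta'$ is simple, since it arises from $\eta$ by contraction with $dy$ and projection to $\R^n$. Condition (ii) holds with $\KK_i\wedge e$ and the sums $\eta\mapsto P_\xi(\eta')$. Condition (i) holds with the single function $(F(\eta')^2+|\eta-\eta'\wedge e|^2)^{1/2}$. This function lies in $\CC$, because it is a supremum of nonnegative combinations of $F(\eta')$ and absolute values of Pl\"ucker coordinates. Now apply Steps 1--4.
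\end{proof}

\subsection{A torus of negative degree in $\CP^2$}
A point of a real surface in $\CP^2$ is \emph{complex} if its tangent plane is a complex line. It is positive or negative according to whether the orientations agree. We use two facts about a generically immersed closed oriented surface $X$, which has finitely many complex points, each of index $\pm1$. See \cite[Theorem 1.1]{Fo1} and \cite[(1.1) and the proof of Theorem 2.1]{Fo2}.
\begin{itemize}
\item (Lai.) The indices of the negative complex points sum to
\[\tfrac12\big(\chi(X)+e_X-c_1(\CP^2)[X]\big),\]
where $e_X$ is the normal Euler number.
\item (Eliashberg--Harlamov, Forstneri\v c.) Suppose two complex points of the same sign and opposite indices are joined by an arc containing no other complex points and no double points. Then an isotopy supported near the arc removes both and creates no new complex points.
\end{itemize}
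Let $E=\C/2\pi(\Z+i\Z)$, with coordinate $w=t+i\theta$. Fix distinct points $x_1,x_2\ne0$ off the circle $t=\pi$.

\begin{lem}\label{torus}
There are smooth maps $G:E\to\CP^2$ and $m:E\to\C^3$ such that
\begin{enumerate}
\item $m$ vanishes only at $0$, and $G=[m]$ elsewhere,
\item $m=w(1,w^2,w^3)$ near $0$, $m$ is holomorphic near $x_1$ and $x_2$, and $|m|=1$ near the circle $t=\pi$,
\item $G(x_1)=G(x_2)$, and $G$ identifies no other pair of points,
\item for each $x\ne0$ there are complex linear forms $\ell_1,\ell_2$ with $\ell_1(m(x))\ne0$ such that $h=\ell_2(m)/\ell_1(m)$ satisfies $3|h_{\bar w}|<|h_w|$ at $x$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a projective line with reversed orientation, and two disjoint coordinate balls away from it. In the first ball take the cusp $z_1^3=z_2^2$, and close it up with a genus one Seifert surface of the trefoil in the boundary sphere. In the second take $z_1z_2=0$, and close it up with the Seifert annulus of the Hopf link. Round the corners and join the three surfaces by tubes, respecting orientations. The result is a torus of degree $-1$, embedded except for one cusp and one positive double point. Parametrize it by $G:E\to\CP^2$ so that $G=[1:w^2:w^3]$ near a closed disc $D_0$ about $0$, and $G$ is holomorphic near closed discs $D_1,D_2$ about $x_1,x_2$, the preimages of the double point.

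Condition (4) is an open condition on the $1$-jet of $G$, and it holds wherever $G$ is a holomorphic immersion. So we can perturb $G$ slightly, away from $0,x_1,x_2$, to make it generic outside the discs while keeping (3), and keeping (4) on the discs. The discs then contain no negative complex points.

To count the other negative complex points, temporarily replace the cusp by $(w^2,w^3-\e\chi(w)w)$, where $\chi$ is a cutoff equal to $1$ near $0$. This adds one positive double point and no negative complex points. The resulting immersed torus $X$ has $e_X=[X]^2-2\cdot2=-3$ and $c_1(\CP^2)[X]=-3$. So the indices of the negative complex points sum to $0$, and we cancel them all along arcs outside the discs.

Near each of the finitely many positive complex points outside the discs, reparametrize $G$ so that $dG$ is complex linear at that point. Then (4) holds there. At any remaining point, the vectors $G_w$ and $G_{\bar w}$ in an affine chart are independent over $\C$. So some affine coordinate $h$ has $h_{\bar w}=0\ne h_w$.

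Finally, the bundle $G^*\mathcal O(-1)\subset E\times\C^3$ has degree $+1$. The local section $w(1,w^2,w^3)$ has a zero of index $+1$. It therefore extends to a section $m$ with no other zero, which we may prescribe near $x_1,x_2$ and normalize near $t=\pi$.
\end{proof}

\subsection{A self-similar surface in $\C^3$}\label{secss}
In this subsection $d=2$, $\R^n=\C^3$, and $\om$ is the K\"ahler form. We identify $\CP^2$ with $\{\om=1\}\subset\Gr$. Let $\chi$ be a cutoff equal to $1$ near $0\in E$ and supported where $m=w(1,w^2,w^3)$. For large integers $k$ set
\[m_k=m-k^{-1}\chi(w)(1,w^2,w^3),\qquad f_k=e^{kw}m_k:\ \C/2\pi i\Z\to\C^3.\]
Then $m_k$ vanishes only at $1/k$, and $[m_k]=G$ elsewhere. Also
\begin{equation}\label{self}
f_k(w-2\pi)=e^{-2\pi k}f_k(w).
\end{equation}
On a fixed disc about $0$, the map $f_k$ is holomorphic and
\[f_k'=kwe^{kw}\big((1,w^2,w^3)+k^{-1}(w-k^{-1})(0,2,3w)\big).\]
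Away from $0$ we use $df_k=ke^{kw}(m_k\,dw+k^{-1}dm_k)$. These formulas show that the oriented tangent planes of $f_k$ define a smooth map $\gamma_k:E\to\Gr$, and that $\gamma_k\to G$ uniformly. Put $K_k=\gamma_k(E)$.

On a compact subset of $E\setminus\{0\}$, the plane $\gamma_k$ is obtained by applying the rotation $e^{ik\theta}$ to a plane field within $O(1/k)$ of $G$ in $C^1$. This rotation fixes $G$. Hence the $\gamma_k$ are uniformly Lipschitz on such a set. We also record that for simple $2$-vectors
\begin{equation}\label{wedge}
2\,\xi\wedge\eta=-(\xi-\eta)\wedge(\xi-\eta).
\end{equation}

\begin{lem}\label{pos}
For each $p\in G(E)$ there are a real $(2,2)$-covector $\Omega$, a neighborhood $W\subset\Gr$ of $p$ and $c_0>0$ with the following property. For large $k$, the set $K_k\cap W$ lies in a submanifold $\KK_k$ of $\Gr$, and
\begin{equation}\label{q}
q(\xi,\eta):=\Omega(\xi\wedge\eta)\ge c_0|\xi-\eta|^2
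\end{equation}
holds on $\CP^2\times\CP^2$, on $\KK_k\times\KK_k$, and on $(K_k\cap W)\times K_k$.
\end{lem}
\begin{proof}
For complex lines, $\om^2(\xi\wedge\eta)=|\xi-\eta|^2$. If $p$ is $G(0)$ or $G(x_1)$, then $f_k$ is holomorphic on a fixed neighborhood of $G^{-1}(p)$. In this case take $\Omega=\om^2$ and $\KK_k=\CP^2$.

Otherwise $p=G(x)$ for a unique $x$, and $x\ne0$. Take $L=(\ell_1,\ell_2):\C^3\to\C^2$ and $h$ from Lemma \ref{torus}(4). Near $x$ we have $Lf_k=(\sigma,\sigma h)$, where $\sigma=e^{kw}\ell_1(m_k)$. Write $d\sigma=k\sigma\vartheta_k$ and $dh=A_k\vartheta_k+B_k\bar\vartheta_k$. Then $\vartheta_k\to dw$, $A_k\to h_w$ and $B_k\to h_{\bar w}$ smoothly. The tangent plane of $Lf_k$ is the graph of $\zeta\mapsto a\zeta+b\bar\zeta$, where
\[a=h+\frac{A_k}k,\qquad b=\frac{\sigma}{\bar\sigma}\,\frac{B_k}k.\]
Since $\sigma/\bar\sigma$ is $e^{2ik\theta}$ times a unimodular function with bounded derivatives, $da=dh+o(1)$ and $|db|\le2|h_{\bar w}|+o(1)$. At $x$, the least singular value of $dh$ is $|h_w|-|h_{\bar w}|>2|h_{\bar w}|$. So there are a disc $D$ about $x$ and $c_1>0$ such that, for large $k$ and $y,y'\in D$,
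\[|a(y)-a(y')|^2-|b(y)-b(y')|^2\ge c_1|y-y'|^2.\]
The left side is the determinant of the difference of the two linear maps. It equals $L^*\mathrm{vol}(\gamma_k(y)\wedge\gamma_k(y'))$, up to a positive factor bounded above and below. By \eqref{wedge},
\[|\gamma_k(y)\wedge\gamma_k(y')|\le C|\gamma_k(y)-\gamma_k(y')|^2\le C|y-y'|^2.\]
Hence $\gamma_k|_D$ is a smooth, uniformly bi-Lipschitz embedding. For small $\delta>0$, the covector $\Omega=L^*\mathrm{vol}+\delta\om^2$ satisfies \eqref{q} on $\KK_k=\gamma_k(D)$. It does so on $\CP^2$ as well, since $L^*\mathrm{vol}$ is nonnegative on pairs of complex lines.

In both cases, uniform convergence gives a fixed neighborhood $W_0$ of $p$ with $K_k\cap W_0\subset\KK_k$. Take a neighborhood $W\Subset W_0$ of $p$. Pairs in $(K_k\cap W)\times(K_k\setminus W_0)$ stay a fixed distance apart and approach $\CP^2\times\CP^2$. So they satisfy \eqref{q} after $c_0$ is halved.
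\end{proof}

\begin{lem}\label{check}
For large $k$, the pair $(\om,K_k)$ satisfies \textup{(i)} and \textup{(ii)} of Lemma \ref{ext}.
\end{lem}
\begin{proof}
Write $K=K_k$. We first fix $p\in G(E)$ and verify the conditions for $\xi,\eta$ in a neighborhood of $p$ independent of $k$.

Take $q,W,c_0$ from Lemma \ref{pos}. Scale $q$ and $c_0$ down so that $\alpha^0=\om-q(p,\cdot)$ is a positive definite $(1,1)$-form. Then $\alpha^0=\sum_{j=1}^3\frac i2\ell_j\wedge\bar\ell_j$, with complex linear forms $\ell_j$ none of which vanishes on $p$. Since $\alpha^0$ is nondegenerate, every $2$-covector $\alpha$ near it is its pullback by a real linear map near the identity. This writes $\alpha=\alpha_1+\alpha_2+\alpha_3$ with $\alpha_j$ simple. Put $P[\alpha]=\sum|\alpha_j|\ge\alpha$.

All $\alpha_j$ are positive on a fixed neighborhood $W_1$ of $p$. On $\CP^2\setminus W_1$ we have $P[\alpha^0]=\alpha^0<\om$. So there is a neighborhood $\mathcal O$ of $\alpha^0$ such that, for $\alpha\in\mathcal O$ and large $k$,
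\begin{equation}\label{P}
P[\alpha]=\alpha\ \text{ on }W_1,\qquad P[\alpha]<\om\ \text{ on }K\setminus W_1.
\end{equation}

\emph{Condition \textup{(ii)} near $p$.} For $\xi\in K$ near $p$, take $P_\xi=P[\om-q(\xi,\cdot)]$. The required properties follow from \eqref{wedge}, \eqref{q} and \eqref{P}.

\emph{Condition \textup{(i)} near $p$.} Write $\hat\xi=\xi/\om(\xi)$, and let $H$ be the convex hull of $\hat K=\{\hat\xi:\xi\in K\}$. Each $X\in H$ equals $\int\hat\xi\,d\lambda$ for a probability measure $\lambda$ on $K$. We claim that for small fixed $r$ and large $k$:
\begin{itemize}
\item[(a)] if $|X-p|\ge r$, then $q(p,X)>c_0r^2/2$,
\item[(b)] if $|X-p|\le r$, then $q(X,X)\ge0$, with equality only if $X\in\hat K$.
\end{itemize}
Since $K$ approaches $\CP^2$, we have $q(p,X)\ge c_0\int|\hat\xi-p|^2d\lambda-o(1)$, and Jensen's inequality gives (a). For (b), fix a neighborhood $W'\Subset W$ of $p$. We have $\int|\xi-p|^2d\lambda\le2|X-p|+o(1)$, so $\lambda(W')\ge1/2$ if $r$ is small. By \eqref{q}, and since $q\ge-o(1)$ on $K\times K$,
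\[q(X,X)\ge c_0\int_W\int_K|\xi-\xi'|^2\,d\lambda\,d\lambda-o(1)\,\lambda(K\setminus W)^2.\]
The double integral is at least $\frac12\dist(W',\Gr\setminus W)^2\lambda(K\setminus W)$, so half of the first term absorbs the second. The double integral vanishes only if $\lambda$ is a point mass. This proves (b).

Fix a small $\e>0$, and then $r$ as above with $\|q\|r<\e$. Let $\eta\notin K$ be so close to $p$ that $\om(\eta)>0$, $|\hat\eta-p|\le r$ and $|q(p,\hat\eta)|\le c_0r^2/2$. We claim that
\[g(X)=q(p,X-\hat\eta)+\e|X-\hat\eta|\]
is positive on $H$. For $|X-p|\ge r$ this follows from (a). For $|X-p|\le r$, use $q(\hat\eta,\hat\eta)=0$ to write
\[q(p,X-\hat\eta)=\tfrac12q(X,X)-q\big(\tfrac12(X+\hat\eta)-p,\,X-\hat\eta\big).\]
By (b), the right side is at least $-\|q\|r|X-\hat\eta|$, and $X\ne\hat\eta$. So $g(X)>0$.

Let $\tau$ be the differential of $g$ at a minimum point $X_0$ in $H$. Then $|\tau-q(p,\cdot)|=\e$, and
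\[\tau(X-\hat\eta)\ge\tau(X_0-\hat\eta)=g(X_0)>0\qquad(X\in H).\]
Thus $\alpha=\om-\tau+\tau(\hat\eta)\om$ satisfies $\alpha<\om$ on $K$ and $\alpha(\eta)=\om(\eta)$. Also $|\alpha-\alpha^0|\le C\e$, so $\alpha\in\mathcal O$ if $\e$ is small. By \eqref{P}, a multiple of $P[\alpha]$ by a factor slightly above $1$ satisfies (i).

\emph{Conclusion.} Finitely many of these neighborhoods cover $G(E)$, and hence $K$ for large $k$. This gives (ii), and it gives (i) when $\eta$ or $-\eta$ lies in their union. For all other $\eta$ we have $|\langle\eta,\cdot\rangle|\le1-c_2$ on $K$, with $c_2>0$ independent of $k$. Since $\min_K\om\to1$, the function $(1+c_2)|\langle\eta,\cdot\rangle|$ satisfies (i).
\end{proof}

\subsection{A calibrated current of unbounded multiplicity}
\begin{lem}\label{knot}
On $\C^2$ there are a positive function $\kappa$ with modulus of continuity $O(1/|\log r|)$, a $C^1$ one-form $b$, a $2$-dimensional integral current $T_0$, and a ball $B$ about $0$ with $\bar B\cap\operatorname{spt}\pd T_0=\emptyset$, such that
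\begin{itemize}
\item $\om+db$ calibrates $T_0$ for the area of the metric $\kappa\,g_{\mathrm{eucl}}$,
\item the multiplicity of $T_0$ is not essentially bounded in $B$,
\item near $\pd B$, the form $b$ is smooth, $T_0$ is a nonempty smooth embedded surface of multiplicity one transverse to $\pd B$, and $\kappa$ is smooth along $T_0$.
\end{itemize}
\end{lem}
\begin{proof}
\emph{The current.} Let $s(\tau)=\frac\pi2\sin^2(\frac{\pi\tau}2)$. For $k\ge k_0$, with $k_0$ large, let $A_k$ be the embedded annulus
\[e^{-k^2-k\tau}\big(\cos s(\tau)\,e^{ik\theta},\ \sin s(\tau)\,e^{i(k+1)\theta}\big),\qquad0<\tau<1,\quad\theta\in\R/2\pi\Z,\]
with the two coordinates exchanged when $k$ is odd. The inner boundary of $A_k$ and the outer boundary of $A_{k+1}$ are circles of multiplicity $k+1$ in the same coordinate axis. Join them by the flat annulus of multiplicity $k+1$. Let $T_0$ be the sum of all these annuli, oriented so that $\om>0$ on them. It has finite mass, and its only boundary is the outer boundary of $A_{k_0}$. Let $B$ have radius $e^{-k_0^2-k_0/2}$.

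On $A_k$ write $r=|x|$ and $\delta=\tau(1-\tau)$. Then $|s'|\le C\delta$, and $\min(\sin s,\cos s)$ is comparable to $\delta^2$. In the variables $(\log r,k\theta)$, the parametrization is uniformly nondegenerate with bounded derivatives at scale $r$. Its two partial derivatives are $x+O(r\delta/k)$ and a multiple of $ix$ plus $O(r\delta^2/k)$. So the tangent plane $\xi$ is within $C\delta/k$ of the complex line $\C x$.

Suppose two points of $A_k$ are within distance $\e r\delta^2/k$, with $\e$ small. Then the arguments of their coordinates differ by $O(\e/k)$ modulo $2\pi$. Subtracting the two arguments shows that their values of $\theta$ differ by $O(\e/k)$, so the points lie on the same local sheet. It follows that for large $k_0$ the normal tube about $A_k$ of variable radius $\varrho=r\delta^2/k^2$ is embedded. It lies in the open spherical shell spanned by $A_k$, so it misses the other tubes and annuli. We write its points as $x+\nu$, with $\nu$ normal to $A_k$ at $x$, and extend functions on $A_k$ constantly in $\nu$.

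\emph{The calibration.} Along $A_k$ put $\beta=\om(\xi)(\xi^*+{*\xi^*})-\om$. This form is self-dual and vanishes on $\xi$, hence also on $\xi^\perp$. It satisfies $|\beta|\le C\delta/k$ and $|\nabla^j\beta|\le Cr^{-j}$. Consequently $d(\iota_\nu\beta)=\beta+O(|\nu|/r)$ on the tube. Define
\[b=\chi\,\iota_\nu\beta,\qquad\chi=\chi_0\big(k^{-1}\log(|\nu|/\varrho)\big),\]
where $\chi_0:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-1/2,\infty)$. Then $|\nabla^j\chi|\le Ck^{-1}|\nu|^{-j}$ for $j=1,2$, and these derivatives vanish where $|\nu|\le e^{-k}\varrho$. Hence
\[|b|\le\frac{C\varrho\delta}k,\quad|\nabla b|\le\frac{C\delta}k,\quad|\nabla^2b|\le\frac{Ce^k}\varrho,\quad db=\chi\beta+O\Big(\frac\delta{k^2}\Big).\]
Set $b=0$ outside the tubes. The first two bounds show that $b$ is $C^1$, including at the boundary circles and at $0$.

Let $\kappa$ be the pointwise Euclidean comass of $\om+db$. Then $\om+db$ has comass $1$ in $\kappa g_{\mathrm{eucl}}$. It equals $\om(\xi)(\xi^*+{*\xi^*})$ on $A_k$, where $\kappa=\om(\xi)$, and it equals $\om$ on the flat annuli. So it calibrates $T_0$.

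\emph{The modulus.} The self-dual form $\om+\chi\beta$ has squared comass
\[\om(\xi)^2+(1-\chi)^2(1-\om(\xi)^2)=1+O(\delta^2/k^2).\]
Thus $|\kappa-1|\le C\delta/k^2$ on the tubes, and $\kappa=1$ elsewhere. On the open set $\{\kappa\ne1\}$, the function $\kappa$ is locally Lipschitz, with local Lipschitz constant at most
\[Ce^k/\varrho\le\exp(Ck^2/\delta)\le\exp(C/|\kappa-1|).\]
Suppose $|\kappa(x)-\kappa(y)|=4a>0$. Along the segment from $x$ to $y$, the function $\kappa$ traverses an interval of length $a$ on which $|\kappa-1|\ge a$. Therefore $|x-y|\ge ae^{-C/a}$, which gives the stated modulus.
\end{proof}

\subsection{Gluing local examples into $M$}
\begin{lem}\label{glue}
Let $M$ and $\Si$ be as in Theorem \ref{rough}. Let $B\subset\R^{c+2}$ be an open ball, and put $U=B\times\TT^{d-2}$. Suppose that, near $\bar U$,
\begin{itemize}
\item $T_1=T_0\times\TT^{d-2}$ is an integral current without boundary, and near $\pd B$ the current $T_0$ is a smooth embedded surface of multiplicity one that meets $\pd B$ transversely in a nonempty set,
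\item $db$ calibrates $T_1$ for an integrand $F_0$, where $b$ is a $C^1$ form that is smooth near $\operatorname{spt}T_1\cap\pd U$.
\end{itemize}
Then there are an embedding $\bar U\subset M$, an integrand $F$ on $M$ and a calibrated cycle $T\in[\Si]$, with $F=F_0$ and $T=T_1$ on $U$. Moreover,
\begin{itemize}
\item if $F_0$ is smooth and elliptic, so is $F$,
\item if $F_0$ is the area of a metric $g_0$ that induces a smooth metric on $T_1$ near $\pd U$, then $F$ can be taken to be the area of $\chi g_0+(1-\chi)g_1$, with $\chi$ and $g_1$ smooth.
\end{itemize}
\end{lem}
\begin{proof}
Embed $\R^{c+2}\times\TT^{d-2}$ in a small coordinate ball of $M$ away from $\Si$. Cut $T_0$ along a sphere slightly larger than $\pd B$, and cap off the resulting link by a connected oriented embedded surface outside that sphere. The product with $\TT^{d-2}$ is a null-homologous cycle. Join it to $\Si$ by a tube away from $\bar U$. This gives $T\in[\Si]$ such that $T'=T\setminus U$ is a connected smooth submanifold with boundary.

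Choose a smooth closed form $\psi$ that vanishes on the coordinate ball and has $\int_\Si\psi>T_1\res U(db)$. Put $\phi_1=\psi+d(\chi_1b)$, where $\chi_1=1$ near $\bar U$ and $\chi_1$ is supported very close to $\bar U$. Then $\phi_1$ is smooth near $T'$, positive on $T'$ near $\pd T'$, and $\int_{T'}\phi_1>0$. Choose a volume form on $T'$ with the same integral that agrees with $\phi_1$ near $\pd T'$. It differs from $\phi_1|_{T'}$ by $da$, with $a$ compactly supported in the interior of $T'$. Extend $a$ smoothly with support off $\bar U$, and set $\phi=\phi_1+da$. Now $\phi$ is positive on $T'$.

Extend the tangent planes of $T'$ to a smooth plane field $\xi$ near $T'$ on which $\phi$ is positive. The kernel $W$ of $X\mapsto(\iota_X\phi)|_\xi$ is a complement of $\xi$. In this splitting, $\phi$ is $\phi|_\xi$ plus terms with at least two factors from $W^*$. Give $\xi$ any smooth metric with volume form $\phi|_\xi$, declare $W\perp\xi$, and give $W$ a very large metric. If a unit simple vector $\eta$ has largest principal angle $\vartheta$ with $\xi$, then
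\[\phi(\eta)\le\cos\vartheta+\tfrac12\sin^2\vartheta\le1.\]
Extending this metric and enlarging it away from $T'$, we get a smooth metric $g_1$ on $M\setminus U$ in which $\phi$ calibrates $T'$.

Let $\chi$ be a cutoff equal to $1$ near $\bar U$ and supported where $\phi=db$ and $T=T_1$. Then $\phi$ calibrates $T$ for $F=\chi F_0+(1-\chi)\,\mathrm{area}_{g_1}$. In the Riemannian case, choose $g_1$ to induce the same metric as $g_0$ on $T'$ in the support of $\chi$. By log-concavity of the determinant, $\phi$ then calibrates $T$ in the metric $\chi g_0+(1-\chi)g_1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}
If $c=1$, the first conclusion is Lemma \ref{hyp}. Otherwise embed $M$ in some $\R^N$. For $v\ge CF(T)$ with $C$ large, Lemma \ref{bound} verifies the hypothesis of Lemma \ref{lift}, so $T$ is integral.

For the second conclusion, put $I=\inf_{Z\in[\Si]}F(Z)$. A minimizer $T$ in $[\Si\bmod v]$ has $F(T)\le I$. So for $v\ge CI$ it has a representative $S$ with $\pd S=0$. By the universal coefficient theorem, $[S]=[\Si]+v[\Pi]$ for some $[\Pi]$. The cycle $S$ minimizes in its class, because reduction mod $v$ does not increase $F$. Fix closed forms $\psi_j$ with integer periods that span $H^d(M,\R)$. Then
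\begin{equation}\label{tors}
v\,|\psi_j([\Pi])|\le|S(\psi_j)|+|\psi_j([\Si])|\le C'I.
\end{equation}
For $v>C'I$ the integers $\psi_j([\Pi])$ vanish, so $[\Pi]$ is torsion.\qed

\section{Proof of Theorems \ref{dens}, \ref{rough}, \ref{ell} and \ref{sum}}
\subsection{Proof of Theorem \ref{dens}}\label{secdens}
Fix a large $k$ and write $f=f_k$, as in Section \ref{secss}. Lemmas \ref{ext} and \ref{check} give a smooth elliptic $F\ge|\om|$ on $\C^3$ with equality on the tangent planes of $f$.

Choose $\delta>0$ so that, on the strip $|t-\pi|\le2\delta$, we have $|m_k|=1$ and $G$ is an embedding. Let $T$ be the pushforward under $f$ of the half cylinder $\{t<\pi+\delta\}$. By \eqref{self}, $T$ has finite mass, and its boundary is the image of the circle $t=\pi+\delta$. On the strip, $|f|=e^{kt}$ and $f$ is an embedding. For $t<\pi-2\delta$ we have $|f|<e^{k(\pi-\delta)}$, since $k$ is large. So $\pd T$ is a smooth embedded circle. Also, near the sphere of radius $e^{k\pi}$, the current $T$ is a smooth embedded surface transverse to that sphere. The form $\om$ calibrates $T$, and the image of every subdomain as well. In particular $T$ is $F$-minimizing.

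The map $f$ is an immersion at its zero $1/k$. By \eqref{self}, disjoint neighborhoods of the points $1/k-2\pi j$, $j\ge0$, map to smooth discs through the origin, all with the same tangent plane $\Pi$. For every $N$, it follows that
\[F(T\res B_r(0))=\int_{\{t<\pi+\delta\}\cap f^{-1}(B_r(0))}f^*\om\ge(N-o(1))\pi r^2\qquad(r\to0).\]
So the density at $0$ is infinite.

Fix $v$ and take $v$ of these discs. For small $r$ they contain graphs $D_1,\dots,D_v$ of height $O(r^2)$ over the disc $D=\Pi\cap B_r(0)$. Vertical homotopy gives $D_j=D+A_j+\pd Q_j$, where the side walls $A_j$ have mass $O(r^3)$. Then
\[R=T-\sum_jD_j+\sum_jA_j\equiv T-\pd\sum_jQ_j\pmod v.\]
Since $T-\sum D_j$ and the $D_j$ are calibrated, $F(R)\le F(T)-v\pi r^2+o(r^2)$. This is less than $F(T)$ for small $r$.\qed

\subsection{Proof of Theorems \ref{rough} and \ref{ell}}
For Theorem \ref{rough}, place the current of Lemma \ref{knot} in $\C^2\times\R^{c-2}$ and take its product with $\TT^{d-2}$. Use the product of $\kappa g_{\mathrm{eucl}}$ with the flat metrics, and let $dy$ be the volume form of the torus. As in Step 5 of Lemma \ref{ext}, the value of $(\om+db)\wedge dy$ on a unit simple vector $\eta$ is the value of $\om+db$ on a simple vector $\eta'$ of norm at most $1$. So this form calibrates the product. Lemma \ref{glue} gives a metric on $M$ with the required modulus, and a calibrated cycle $T\in[\Si]$. For every $v$, the multiplicity of $T$ exceeds $v/2$ on a set of positive measure. Hence reduction mod $v$ strictly decreases its area, which proves \eqref{gap}.

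For Theorem \ref{ell}, place the current of Section \ref{secdens} in $\C^3\times\R^{c-4}$ and take its product with $\TT^{d-2}$. By the last statement of Lemma \ref{ext}, $\om\wedge dy$ calibrates it for a smooth elliptic integrand. Apply Lemma \ref{glue} with $B$ the ball of radius $e^{k\pi}$. We obtain a smooth elliptic $F$ on $M$ and a calibrated cycle $T\in[\Si]$. The modification in Section \ref{secdens}, multiplied by $\TT^{d-2}$, preserves the class mod $v$. It removes energy of order $r^2$ and adds $O(r^3)$. This proves \eqref{gap}.

In both cases minimizers mod $v$ exist, by Section \ref{secell}. Suppose one is represented by an integral cycle $S$. Then $F(S)<F(T)$ by \eqref{gap}. If $v$ is large, \eqref{tors} shows that $[S]-[T]$ is torsion. The calibration then gives $F(S)\ge F(T)$, a contradiction.\qed

\subsection{Proof of Theorem \ref{sum}}
The modulus $|\log r|^{-p}$ satisfies the Dini condition at $0$ when $p>1$. So the positive statements follow from Theorem \ref{main}. The negative ones follow from Theorems \ref{rough} and \ref{ell}, applied to a coordinate subtorus of $\TT^{d+c}$.\qed

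\end{document}
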